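\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wh}[1]{\widehat{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Learning Fourier-sparse Signals without a Frequency Gap\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the interpolation of a signal $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi\langle f_j,t\rangle}$ on the window $[0,1]^d$ from samples of $y=x+\eta$. The noise $\eta$ is adversarial, and the frequencies $f_j\in[-F,F]^d$ may be arbitrarily close. For $d=1$, nearly linear time is known to suffice. For large $d$, the known efficient algorithms need a frequency gap or restrictions on the amplitudes. We remove these assumptions and determine what the dimension costs.
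\begin{enumerate}
\item We give an algorithm that runs in time $\poly(k,d,\log\frac F\delta,\frac1\epsilon,\frac1\beta)$. Its output has $\ell_2$ error at most $(1+\epsilon)\|\eta\|+\delta\|x\|$ outside a $\beta$ fraction of the window, for every signal and every noise level.
\item The exceptional set is necessary, and we determine the cost of removing it. Let $\Gamma=(C_0\ln(2+k/d))^{\min\{k,d\}}$ for a large constant $C_0$. The same error bound holds on the whole window with $\Gamma\cdot\poly(k,d,\log\frac F\delta,\frac1\epsilon)$ samples and time, and every algorithm needs $\Gamma^{\Omega(1)}$ samples. In particular, for $d\le k$, interpolation on the whole window has polynomial complexity exactly when $d=O(\log k/\log\log k)$.
\end{enumerate}
Our algorithms never estimate a frequency. They rest on a general theorem: a tensor train of rank $k$ can be recovered from polynomially many noisy entries, with error $1+\epsilon$ times the noise outside a small set, and with no assumption on its incoherence or conditioning.
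\end{abstract}

\section{Introduction}
A signal on $\R^d$ is \emph{$k$-Fourier-sparse} if it has the form $x(t)=\sum_{j=1}^k\alpha_je^{2\pi\bi\langle f_j,t\rangle}$ with $\alpha_j\in\C$ and $f_j\in\R^d$. We are given $k$ and a bandlimit $F\ge1$ with $f_j\in[-F,F]^d$. We may sample $y=x+\eta$ at points of our choice in a window, which we rescale to be $[0,1]^d$. The noise $\eta$ is any fixed square-integrable function. The goal is to output $\tilde x$ whose distance from $x$ is comparable to $\|\eta\|$, where $\|\cdot\|$ is the $\ell_2$ norm on the window.

Close frequencies cannot be told apart under noise \cite{Moi15}, but the signal itself may still be recoverable. Chen, Kane, Price, and Song \cite{CKPS16} proved this for $d=1$, with an algorithm that needs no frequency gap and runs in time $\poly(k,\log F)$. Later work reduced the number of samples to $\tilde O(k^4)$ \cite{CP19,SSWZ23}. Cai, Chen, Shao, and Wang \cite{CCSW26a}, whose paper is our starting point, obtained $\tilde O(k^2)$ samples in exponential time. They also obtained $\tilde O(k^3)$ samples in polynomial time under a growth conjecture, which Zhang \cite{Zha26} proved. Their subsequent paper \cite{CCSW26b} reaches $\tilde O(k)$ samples and time at constant accuracy.

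Much less is known in high dimensions. Robust algorithms exist when the frequencies are separated \cite{HK15,JLS23,KKLZ26}. The method of \cite{CKPS16,SSWZ23,CCSW26a} avoids separation by fitting a polynomial times a wave near each coarse frequency estimate. These polynomials have degree at least $k-1$, so in $d$ variables they have exponentially many coefficients. This leaves a basic question. Can a Fourier-sparse signal with no frequency gap be interpolated in time polynomial in both $k$ and $d$?

\subsection{Our Results}
The answer is yes on almost all of the window and no on the whole window. Throughout, $\epsilon,\beta,\delta\in(0,1)$, and $\poly(\cdot)$ is a fixed polynomial whose degree and coefficients do not depend on $d$.

\begin{theorem}\label{thm:main}
There is an algorithm that uses $\beta^{-1}\cdot\poly(k,d,\log\frac{2F}\delta,\frac1\epsilon)$ samples and time, with the following guarantee. For every $k$-Fourier-sparse $x$ with frequencies in $[-F,F]^d$, there is a set $G\subseteq[0,1]^d$ of volume at least $1-\beta$ such that, for every noise $\eta$, the output satisfies with probability $0.99$
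\begin{equation}\label{eq:main}
\|(\tilde x-x)\cdot\one_G\|\le(1+\epsilon)\|\eta\|+\delta\|x\|.
\end{equation}
The output can be stored and evaluated, without further samples, at cost $\poly(k,d,\log\frac{2F}\delta,\frac1\epsilon)$.
\end{theorem}

The algorithm does not know $G$, $\|\eta\|$, or $\|x\|$. The amplitudes may be arbitrarily large and may cancel. As in one dimension, the cost is polylogarithmic in both the bandlimit and the precision $1/\delta$. In two natural settings the set $G$ disappears from the statement.

\begin{corollary}\label{cor:lp}
Each of the following can be achieved with probability $0.98$ in time $\poly(k,d,\log 2F,\frac1\epsilon)$.
\begin{enumerate}
\item For fixed $p\in[1,2)$, $\|\tilde x-x\|_{L^p}\le(1+\epsilon)\|\eta\|+\epsilon\|x\|$. The degree of the polynomial depends on $p$.
\item Given a bound $A\ge\max_t|x(t)|$, such as $A=\sum_j|\alpha_j|$, $\|\tilde x-x\|\le(1+\epsilon)\|\eta\|+\epsilon A$.
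\end{enumerate}
\end{corollary}

The next two theorems describe the remaining case, which is $p=2$ with unrestricted amplitudes. For a large absolute constant $C_0$, define
\[
\Gamma(k,d):=\big(C_0\ln(2+k/d)\big)^{\min\{k,d\}}.
\]

\begin{theorem}\label{thm:whole}
The guarantee \eqref{eq:main} can be achieved with $G=[0,1]^d$ using $\Gamma(k,d)\cdot\poly(k,d,\log\frac{2F}\delta,\frac1\epsilon)$ samples and time. The output still has size and evaluation time $\poly(k,d,\log\frac{2F}\delta,\frac1\epsilon)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $k\ge2$, $F=1$, and $\ell:=\min\{k-1,d\}$. Suppose that an adaptive randomized algorithm takes $m$ samples, and achieves $\|\tilde x-x\|<\|x\|$ with probability $2/3$ whenever $x\ne0$ and $\|\eta\|\le2^{-\ell}\|x\|$. Then
\[
m\ge\frac16e^{\ell/200},\qquad\text{and}\qquad m\ge\frac13\left(\frac{\ln(k/(10d))}{1024}\right)^d\quad\text{if }k>10d.
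\]
In particular, $m\ge\Gamma(k,d)^c/6$ for an absolute constant $c>0$.
\end{theorem}

Thus, up to polynomial factors, interpolation on the whole window costs $2^{\Theta(k)}$ when $k\le d$, and $\Theta(\log(k/d))^d$ when $k/d$ is large. The lower bound holds for exponentially small noise and unlimited computation. The upper bound for $k>d$ uses the growth bound conjectured in \cite{CCSW26a} and proved in \cite{Zha26}.

Both algorithms come from a theorem about tensors. An array on $[q]^n$ has \emph{tensor-train rank} at most $k$ if, for every $i$, it has rank at most $k$ as a matrix whose rows are indexed by the first $i$ symbols.

\begin{theorem}[Informal version of Theorem~\ref{thm:tensor}]
Let $x:[q]^n\to\C$ have tensor-train rank at most $k$. From $\poly(n,q,k,\frac1\epsilon,\frac1\beta)$ entries of $x+\eta$, one can compute in polynomial time a tensor train whose error is at most $(1+\epsilon)\|\eta\|$ outside a $\beta$ fraction of the entries.
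\end{theorem}

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
Result & dimension & needs a gap & region & samples\\
\hline
\cite{CCSW26a,Zha26} & $1$ & no & whole window & $\tilde O(k^3)$\\
\cite{CCSW26b} & $1$ & no & whole window & $\tilde O(k)$\\
\cite{JLS23} & constant & yes & whole window & $\tilde O(k)$\\
\cite{KKLZ26} & any & yes & (recovers frequencies) & $\poly(k,d)$\\
Theorem~\ref{thm:main} & any & no & a $1-\beta$ fraction & $\poly(k,d)/\beta$\\
Theorem~\ref{thm:whole} & any & no & whole window & $\Gamma\cdot\poly(k,d)$\\
Theorem~\ref{thm:lower} & any & no & whole window & at least $\Gamma^{\Omega(1)}$\\
\hline
\end{tabular}
\caption{Sample complexity, suppressing the dependence on the bandlimit, gap, and accuracy. Each algorithm listed runs in time polynomial in its sample bound.}
\end{table}

\subsection{Related Works}
\paragraph{Sparse Fourier transforms in high dimensions.}
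For frequencies on a grid, there are algorithms whose cost is polynomial in the dimension; see \cite{KVZ19,CL26}. Off the grid, the algorithm of Jin, Liu, and Song \cite{JLS23} is nearly linear for constant $d$, and that of Kalavasis, Kothari, Li, and Zampetakis \cite{KKLZ26} is polynomial in $d$. Both assume a gap. Diakonikolas and Kane \cite{DK25} learn sums of cosines without a gap from Gaussian examples, for positive amplitudes and small frequencies. We know of no earlier guarantee for general signals whose cost is polynomial in $d$. Giving up part of the window has a precedent for $d=1$ in the work of Li, Liu, and Moitra \cite{LLM22}.

\paragraph{Tensor trains.}
The sweep through nested subspaces that we use is that of Oseledets's TT-SVD \cite{Ose11}. The observation that a wave has rank one in the digits of its argument is due to Khoromskij \cite{Kho11}. Sketching gives approximations with relative error when the whole tensor can be read \cite{MWZ24}. Cross interpolation \cite{OT10} reads few entries, but its error bounds, such as \cite{Sav14}, assume index sets of maximal volume and lose factors that depend on the rank and the conditioning.

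\paragraph{Learning low-rank models.}
Without noise, arrays of low tensor-train rank can be learned as multiplicity automata \cite{BBBKV00}. Related algorithms learn low-rank sequence models from conditional or logit queries \cite{LM25,GLS25}. Bakshi et al.\ \cite{BBK25} use a sweep for agnostic tomography of matrix product states. These three works bound an additive error for a normalized object. Here the error must be proportional to the noise, however large the signal is.

\paragraph{Tools.}
Our thinning step is the randomized form of Carath\'eodory's theorem used in balanced sampling \cite{DT04}; a deterministic form is the recombination method of \cite{LL12}. Lemma~\ref{lem:trim} is a variant of the outlier removal of Dunagan and Vempala \cite{DV04}, with soft weights as in \cite{Mar76}. The averaging argument for \eqref{eq:interior} is that of Borwein and Erd\'elyi \cite{BE00}. The proof of Lemma~\ref{lem:fourth} for $k\le d$ follows the method of \cite{NSV03}.

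\subsection{Discussion}
Our results have limitations, and each suggests a question.
\begin{enumerate}
\item The exponents in our polynomials are large, and for $d=1$ our algorithm is much slower than that of \cite{CCSW26b}. Do $k\cdot\poly(d,\log kF)$ samples suffice in Theorem~\ref{thm:main}?
\item Our output is a product of small matrices. Can it be made $\poly(k,d)$-Fourier-sparse?
\item Our samples are adaptive, and our running times count exact arithmetic operations. Is there a nonadaptive or numerically stable algorithm with the same guarantee?
\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and states the known inequalities that we use. Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:tensor} proves the tensor theorem, and Section~\ref{sec:energy} proves two inequalities for Fourier-sparse signals. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:whole} and Corollary~\ref{cor:lp}.

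\section{Preliminaries}\label{sec:prelim}
For a box or a finite set $B$, we write $\|g\|_B^2$ for the \emph{mean} of $|g|^2$ over $B$. We omit $B$ when it is the whole domain of $g$. For a measure $\mu$, we write $\|g\|_\mu^2:=\int|g|^2\,d\mu$. A \emph{density} is a positive function $\nu$ of mean one, and $\Pr_\nu[S]$ is the mean of $\nu\one_S$. The operator and Hilbert--Schmidt norms are $\|\cdot\|_\op$ and $\|\cdot\|_\HS$. The letter $C$ denotes absolute constants.

Running times count exact real arithmetic operations, including logarithms, exponentials, and the generation of uniform random numbers. A singular value decomposition of an $s\times M$ matrix costs $\poly(s)\cdot M$.

\paragraph{Properties of Fourier-sparse signals.}
Translations, affine changes of variable, and restrictions to lines all preserve $k$-Fourier-sparsity.

\begin{lemma}\label{lem:known}
There is an absolute constant $C_1\ge1$ such that the following hold for every $k$-Fourier-sparse $g$ on $\R$ and every interval $J$.
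\begin{enumerate}
\item $\max_J|g|\le3k\|g\|_J$ \cite[Theorem 2.3]{Erd17}.
\item $|g(s)|\le C_1k\,e^{C_1k\sqrt{s-1}}\max_{[-1,1]}|g|$ for $1\le s\le2$ \cite[Theorem 1.1]{Zha26}.
\item $\max_J|g|\le(C_1|J|/|E|)^{k-1}\sup_E|g|$ for every $E\subseteq J$ of positive measure \cite{Naz94}.
\end{enumerate}
\end{lemma}

\begin{lemma}[Geometric Kannan--Lov\'asz--Simonovits lemma \cite{NSV03}]\label{lem:nsv}
Let $B$ be a convex body, let $E\subseteq B$ be closed, and let $\lambda>1$. Let $E_\lambda$ be the set of $t\in E$ such that $|E\cap J|\ge(1-1/\lambda)|J|$ for every segment $J$ with $t\in J\subseteq B$. Then $\mathrm{vol}(E_\lambda)/\mathrm{vol}(B)\le(\mathrm{vol}(E)/\mathrm{vol}(B))^\lambda$.
\end{lemma}

\section{Overview}\label{sec:overview}
\paragraph{From signals to tensors.}
Write each coordinate of $t$ in base $q$ and concatenate the digits. A wave is a product of one factor per digit. After discretization, $x$ is therefore an array of tensor-train rank at most $k$ on words of length $n=O(d\log(2kdF/\delta))$. This holds however close the frequencies are.

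\paragraph{An ideal sweep.}
Suppose that we could compute orthogonal projections exactly. We would build small spaces $W_1,\dots,W_n$, where $W_i\subseteq W_{i-1}\otimes\C^q$ consists of functions of the first $i$ digits. To choose $W_i$, we would fix the remaining digits at random, project the resulting columns of $y$ onto $W_{i-1}\otimes\C^q$, and keep the dominant directions.

Let $Q_i$ project onto what is discarded at step $i$. The discarded part of $y$ is nearly uncorrelated with the rows of $x$. So signal is lost only where noise cancels it, and the loss is at most about $\|Q_i\eta\|$. The $Q_i$ are mutually orthogonal, so these losses, together with the noise that survives, add in squares to at most $\|\eta\|^2$.

\paragraph{The obstacle.}
The projections cannot be estimated well enough by sampling. The error of a Monte Carlo estimate scales with the function being projected. Here $x$ can be exponentially larger than the noise, and almost all of its energy can lie on points that we never see. Interpolating on a few selected rows is exact on the signal, but it may amplify the noise at each of the $n$ steps.

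\paragraph{Our approach.}
We replace the uniform measure on prefixes by a measure $\mu_i$ with small support. At each step we extend its points by one digit in all possible ways, and then thin the result. The thinning has two properties.
\begin{itemize}
\item It is \emph{exact} on the inner products within $W_i$, and on those between $W_i$ and the dominant columns of the data. Hence the size of the signal never enters the error.
\item It is \emph{unbiased}. Hence the energy of the noise under $\mu_i$ is a martingale in $i$, and the noise is not amplified.
\end{itemize}
The resulting fits may be far from the orthogonal projections of $x$. We show that they need only be close to the orthogonal projections of $\eta$. Random columns do not represent rare columns of high leverage, and these make up the exceptional set.

\paragraph{The whole window.}
The exceptional set is harmless if a Fourier-sparse signal cannot put much energy on a set that our sampling distribution rarely visits. Lemma~\ref{lem:fourth} shows that probability about $1/\Gamma$ is rare enough. The lower bound uses signals that hide at this scale, either along a random diagonal or near a corner at $d$ independent random distances from the faces.

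\section{Recovering Low-Rank Tensors}\label{sec:tensor}
Let $\Omega:=[q]^n$ and $H_i:=L^2([q]^i)$, with the uniform probability measure. At \emph{cut} $i$, a word splits into a prefix $a\in[q]^i$ and a suffix $c$. A function $f$ then has \emph{columns} $f_c:=f(\cdot,c)\in H_i$ and \emph{rows} $f(a,\cdot)$. An operator on $H_i$ acts on functions of longer words column by column. A function of the suffix acts by multiplication. A \emph{tensor train of width $K$} is a function $w\mapsto A_n(w_n)\cdots A_1(w_1)$ with matrices of size at most $K\times K$.

For each $i\in[n]$, let $V_i$ be the span of the rows of $x$ at cut $i$. Let $\nu_i$ be a density on the suffixes at cut $i$ that we can sample and evaluate efficiently. Set
\[
\theta:=\frac{\epsilon}{16n},\quad\gamma:=\frac{\theta^2}{1000n},\quad K:=k+\Big\lceil\frac{4k}\gamma\Big\rceil,\quad R:=\Big\lceil\frac{8n}\gamma\Big\rceil,\quad M:=\Big\lceil\frac{k^2}{\beta\gamma}\Big\rceil.
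\]

\begin{theorem}\label{thm:tensor}
Suppose that $\dim V_i\le k$ for all $i$. There are sets $S_i$ of suffixes with $\Pr_{\nu_i}[S_i]\le\beta$, not depending on $\eta$, for which the following holds. Given $y=x+\eta$, Algorithm~\ref{alg:sweep} reads $O(qk^4n^{14}/(\beta\epsilon^8))$ entries and runs in time $\beta^{-1}\poly(n,q,k,1/\epsilon)$. It outputs a tensor train $h$ of width $K$ with $\E\|h\|^2\le\|y\|^2$. With probability $0.995$:
\begin{enumerate}
\item[(a)] $\|(h-x)\one_G\|\le(1+\epsilon)\|\eta\|$, where $G$ is the set of words whose suffix at cut $i$ lies outside $S_i$ for every $i$;
\item[(b)] if moreover $\|g\one_{S_i}\|\le\theta\|g\|$ for all $i$ and all $g\in V_i$, then $\|h-x\|\le(1+\epsilon)\|\eta\|$.
\end{enumerate}
\end{theorem}

The algorithm uses the following subroutine.

\begin{lemma}[Thinning]\label{lem:thin}
Given a probability measure $\mu$ of finite support and $s$ real functions, one can sample in polynomial time a probability measure $\mu'$ on at most $s+1$ points of $\supp(\mu)$, such that $\E\mu'=\mu$ and the $s$ functions always have the same integrals under $\mu'$ and $\mu$.
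\end{lemma}
\begin{proof}
If the support has more than $s+1$ points, it carries a nonzero signed measure $v$ that annihilates the $s$ functions and the constants. Then $v$ takes both signs. Let $r_+,r_->0$ be the largest numbers with $\mu+r_+v\ge0$ and $\mu-r_-v\ge0$. Move to the first measure with probability $r_-/(r_++r_-)$, and otherwise to the second. This preserves the expectation and the integrals, and it shrinks the support. Repeat.
\end{proof}

\begin{algorithm}[h]
\caption{Sweep with Exact and Unbiased Thinning}\label{alg:sweep}
\begin{algorithmic}[1]
\State Let $W_0:=H_0=\C$, and let $\mu_0$ be the unit mass on the empty prefix.
\For{$i=1,\dots,n$}
\State Let $U_i:=W_{i-1}\otimes\C^q\subseteq H_i$ and $\mu_i^-:=\mu_{i-1}\times(\text{uniform on }[q])$.
\State Draw suffixes $c_1,\dots,c_M$ independently from $\nu_i$. Read $y$ on $\supp(\mu_i^-)\times\{c_1,\dots,c_M\}$.
\State Let $Y_i:\C^M\to L^2(\mu_i^-)$ have columns $y_{c_l}/\sqrt{M\nu_i(c_l)}$.
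\State Let $Z_i$ be the span of its top $K$ left singular vectors (its range, if the rank is smaller).
\State Let $W_i\subseteq U_i$ consist of the least-squares fits in $U_i$, under $\mu_i^-$, of the elements of $Z_i$.
\State\label{line:thin} Let $\mu_i$ be the average of $R$ independent thinnings of $\mu_i^-$, each preserving
\Statex \hspace{4em} $\int z\overline w$ for all $w\in W_i$ and $z\in W_i+Z_i$.
\EndFor
\State \Return the least-squares fit $h\in W_n$ of $y$ under $\mu_n$.
\end{algorithmic}
\end{algorithm}

By induction, $\|g\|_{\mu_i^-}=\|g\|$ for $g\in U_i$, and $\|g\|_{\mu_i}=\|g\|$ for $g\in W_i$. The first identity follows column by column from the second at level $i-1$. The second follows from the first by line~\ref{line:thin}. In particular, all the fits are unique.

For an orthonormal basis $(\phi_r)$ of $W_i$, define
\[
P_if:=\sum_r\Big(\int f\overline{\phi_r}\,d\mu_i\Big)\phi_r,\qquad\Pi_if:=\sum_r\langle f,\phi_r\rangle\phi_r,\qquad D_i:=P_{i-1}-P_i,\qquad Q_i:=\Pi_{i-1}-\Pi_i.
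\]
Thus $P_i$ is the least-squares fit in $W_i$ under $\mu_i$, and $\Pi_i$ is the orthogonal projection onto $W_i$. We have $P_0=\Pi_0=I$ and $h=P_ny$. On $H_i$, the operator $P_{i-1}$ is the least-squares fit in $U_i$ under $\mu_i^-$. Therefore $D_i$ reads its argument only on $\supp(\mu_i^-)$.

Since $W_i\subseteq U_i$, the projections $\Pi_i$ on $L^2(\Omega)$ are nested. Hence
\begin{equation}\label{eq:orth}
Q_1,\dots,Q_n,\Pi_n\text{ are mutually orthogonal projections whose sum is }I.
\end{equation}

The analysis has three parts. The first records what the thinning guarantees.

\begin{lemma}\label{lem:sweep}
Condition on the suffixes drawn at all levels.
\begin{enumerate}
\item $D_iz=0$ for every $z\in Z_i$.
\item If $f\in L^2(\mu_i^-)$ is determined before the thinning at level $i$, then $\E\|D_if\|^2\le2\|f\|_{\mu_i^-}^2$, where the expectation is over this thinning.
\item For fixed $f\in H_i$, we have $\E\|f\|_{\mu_i}^2=\E\|f\|_{\mu_i^-}^2=\|f\|^2$ and $\E\|(P_i-\Pi_i)f\|^2\le\frac iR\|f\|^2$.
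\end{enumerate}
\end{lemma}

The second bounds the leverage of any low-dimensional space after a small set is damped.

\begin{lemma}[Trimming]\label{lem:trim}
Let $V$ be a space of dimension at most $k$ of functions on a finite set, and let $\nu$ be a density on that set. There is a function $\chi$ with values in $[0,1]$ such that $\Pr_\nu[\chi<1]\le\beta$ and
\[
|\chi(c)g(c)|^2\le\frac k\beta\,\nu(c)\,\|\chi g\|^2\qquad\text{for all $g\in V$ and all $c$.}
\]
\end{lemma}

Let $\chi_i$ be given by Lemma~\ref{lem:trim} for $V_i$ and $\nu_i$, and set $S_i:=\{\chi_i<1\}$. The third part charges the signal lost at a cut to the noise discarded at that cut.

\begin{lemma}\label{lem:cut}
For each $i$, with probability at least $1-4/(1000n)$, there is a function $\zeta_i$ on $\Omega$ with
\[
Q_i\zeta_i=\zeta_i,\qquad\|\zeta_i\|\le\|Q_i\eta\|,\qquad\|\chi_iD_ix+\zeta_i\|\le8\theta\|\eta\|.
\]
\end{lemma}

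We prove the theorem first and the three lemmas afterwards.

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Since $W_i$ and $Z_i$ have dimension at most $K$, line~\ref{line:thin} imposes at most $4K^2$ real constraints. So $|\supp(\mu_i)|\le5RK^2$, and the algorithm reads at most $5nqRK^2M$ entries. This is the stated bound. The only suffix at cut $n$ is empty, so the last line needs no new entries.

We store an orthonormal basis of $W_i$ by its coordinates in $W_{i-1}\otimes\C^q$. This exhibits $h$ as a tensor train of width $K$, and makes every step polynomial in $n,q,K,R$ and linear in $M$. Bessel's inequality and Lemma~\ref{lem:sweep}(3) give $\E\|h\|^2\le\E\|y\|^2_{\mu_n}=\|y\|^2$.

Let $\sigma:=\|\eta\|$. By Lemma~\ref{lem:sweep}(3), $\E\|(P_n-\Pi_n)\eta\|^2\le\gamma\sigma^2$. By Markov's inequality, $\|(P_n-\Pi_n)\eta\|\le\theta\sigma$ except with probability $1/(1000n)$. With probability $0.995$, this bound and the conclusion of Lemma~\ref{lem:cut} for every $i$ hold together. Since $h-x=P_n\eta-\sum_iD_ix$,
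\begin{equation}\label{eq:decomp}
h-x=\Big(\Pi_n\eta+\sum_i\zeta_i\Big)+\Big((P_n-\Pi_n)\eta-\sum_i(\chi_iD_ix+\zeta_i)\Big)-\sum_i(1-\chi_i)D_ix.
\end{equation}
By \eqref{eq:orth}, the first bracket has squared norm
\[
\|\Pi_n\eta\|^2+\sum_i\|\zeta_i\|^2\le\|\Pi_n\eta\|^2+\sum_i\|Q_i\eta\|^2=\sigma^2.
\]
The second bracket has norm at most $9n\theta\sigma$. The last sum vanishes on $G$. This proves (a).

For (b), every row of $D_ix$ at cut $i$ lies in $V_i$. Hence $\|(1-\chi_i)D_ix\|\le\theta\|D_ix\|$, and
\[
(1-\theta)\|D_ix\|\le\|\chi_iD_ix\|\le(1+8\theta)\sigma.
\]
As $\theta\le1/16$, this gives $\|D_ix\|\le2\sigma$. The last sum in \eqref{eq:decomp} therefore has norm at most $2n\theta\sigma$. Altogether $\|h-x\|\le(1+11n\theta)\sigma\le(1+\epsilon)\sigma$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sweep}}
Condition on everything before the thinning at level $i$, and let $f\in L^2(\mu_i^-)$. For a measure $\mu'$, put $b(\mu'):=(\int f\overline{\phi_r}\,d\mu')_r$. The coordinates of $P_if$ are $b(\mu_i)$. Since $\phi_r\in U_i$, we have $\int f\overline{\phi_r}\,d\mu_i^-=\langle P_{i-1}f,\phi_r\rangle$. So the coordinates of $\Pi_iP_{i-1}f$ are $b(\mu_i^-)$.

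If $f\in Z_i$, then $b(\mu_i)=b(\mu_i^-)$ by line~\ref{line:thin}, and $P_{i-1}f\in W_i$ by the definition of $W_i$. Thus $P_if=\Pi_iP_{i-1}f=P_{i-1}f$, which proves (1).

For general $f$, let $\mu'$ be one of the $R$ thinnings. Then $\E b(\mu')=b(\mu_i^-)$. The $\phi_r$ remain orthonormal under $\mu'$, so Bessel's inequality gives $\E|b(\mu')|^2\le\E\|f\|_{\mu'}^2=\|f\|_{\mu_i^-}^2$. Averaging the $R$ independent copies yields
\begin{equation}\label{eq:xi}
P_if=\Pi_iP_{i-1}f+\xi,\qquad\E\xi=0,\qquad\E\|\xi\|^2\le\|f\|_{\mu_i^-}^2/R.
\end{equation}
Now $D_if=(I-\Pi_i)P_{i-1}f-\xi$ and $\|P_{i-1}f\|\le\|f\|_{\mu_i^-}$. This proves (2).

For (3), unbiasedness and induction show that $\E\mu_i^-$ and $\E\mu_i$ are uniform on $[q]^i$. By \eqref{eq:xi} and the identity $\Pi_i=\Pi_i\Pi_{i-1}$,
\[
(P_i-\Pi_i)f=\Pi_i(P_{i-1}-\Pi_{i-1})f+\xi.
\]
The first term is determined before the thinning, and $\xi$ has conditional mean zero. Hence
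\[
\E\|(P_i-\Pi_i)f\|^2\le\E\|(P_{i-1}-\Pi_{i-1})f\|^2+\|f\|^2/R.
\]
Induction, applied to the $q$ columns of $f$ at cut $i-1$, finishes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:trim}}
Let $L:=k/\beta$ and fix $\lambda>0$. Consider all $\chi$ with values in $[0,1]$ that satisfy
\begin{equation}\label{eq:trim}
|\chi(c)g(c)|^2\le L\nu(c)\big(\|\chi g\|^2+\lambda\|g\|^2\big)\qquad\text{for all $g\in V$ and all $c$.}
\end{equation}
They form a compact set containing $0$. Choose one that maximizes $\sum_c\chi(c)$.

Let $(g_r)$ be an orthonormal basis of $V$ for the squared norm $\|\chi g\|^2+\lambda\|g\|^2$. The constraint at $c$ says that $\sum_r|\chi(c)g_r(c)|^2\le L\nu(c)$, and its left side is continuous in $\chi$. Raising $\chi(c)$ only relaxes the constraints at the other points. By maximality, the constraint at $c$ is therefore an equality whenever $\chi(c)<1$. Taking means,
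\[
L\Pr\nolimits_\nu[\chi<1]\le\sum_r\|\chi g_r\|^2\le k.
\]
Finally, let $\lambda\to0$ along a sequence for which the maximizers converge. The limit satisfies \eqref{eq:trim} with $\lambda=0$. Its set $\{\chi<1\}$ is contained in the corresponding set of all but finitely many terms, so it has probability at most $\beta$.\qed

\subsection{Proof of Lemma~\ref{lem:cut}}
We drop the index $i$ from $\chi,\nu,Y$, and write $\sigma:=\|\eta\|$ and $L:=k/\beta$. Let $u(c)$ be the column vector of values at $c$ of an orthonormal basis of $\chi V_i$. It has at most $k$ coordinates. With $\E_c$ denoting the uniform mean over suffixes,
\[
\E_c[u(c)u(c)^*]=I,\qquad|u(c)|^2\le L\nu(c),\qquad\chi(c)x_c=Xu(c)
\]
for a fixed linear map $X$ into $H_i$. Define
\[
N:=\E_c[\chi(c)\eta_cu(c)^*],\qquad
\wh N:=\frac1M\sum_l\frac{\chi(c_l)\eta_{c_l}u(c_l)^*}{\nu(c_l)},\qquad
\wh\Sigma:=\frac1M\sum_l\frac{u(c_l)u(c_l)^*}{\nu(c_l)}.
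\]
Let $\zeta_i$ be the function whose column at $c$ is $Q_iNu(c)$. Then $Q_i\zeta_i=\zeta_i$. Bessel's inequality in each row gives $\|\zeta_i\|=\|Q_iN\|_\HS\le\|Q_i\eta\|$, and likewise $\|N\|_\HS\le\sigma$. Moreover,
\begin{equation}\label{eq:goal}
\|\chi D_ix+\zeta_i\|=\|D_iX+Q_iN\|_\HS.
\end{equation}

\paragraph{An exact identity.}
Let $T$ be the matrix whose $l$-th row is $\chi(c_l)u(c_l)^*/\sqrt{M\nu(c_l)}$. On $\supp(\mu_i^-)$, we have $YT=X\wh\Sigma+\wh N$. Let $Y'$ be $Y$ minus its projection onto $Z_i$. By Lemma~\ref{lem:sweep}(1), $D_iY=D_iY'$. Therefore
\begin{equation}\label{eq:identity}
D_iX\wh\Sigma=-Q_iN+\Xi,\qquad\text{where}\quad\Xi:=D_iY'T-(D_i-Q_i)\wh N-Q_i(\wh N-N).
\end{equation}

\paragraph{Four second moments.}
The matrices $\wh\Sigma$ and $\wh N$ are averages of $M$ independent terms with means $I$ and $N$. Thus
\begin{align}
\E\|\wh\Sigma-I\|_\HS^2&\le\frac1M\E_c\frac{|u(c)|^4}{\nu(c)}\le\frac{Lk}M\le\gamma,\label{eq:m1}\\
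\E\|\wh N-N\|_\HS^2&\le\frac1M\E_c\frac{\|\eta_c\|^2|u(c)|^2}{\nu(c)}\le\frac{L\sigma^2}M\le\gamma\sigma^2.\label{eq:m2}
\end{align}
In particular, $\E\|\wh N\|_\HS^2\le2\sigma^2$. Once the suffixes are fixed, so is $\wh N$. Since $D_i-Q_i=(P_{i-1}-\Pi_{i-1})-(P_i-\Pi_i)$, Lemma~\ref{lem:sweep}(3) gives
\begin{equation}\label{eq:m3}
\E\|(D_i-Q_i)\wh N\|_\HS^2\le\frac{4n}R\cdot2\sigma^2\le\gamma\sigma^2.
\end{equation}

Next, $Y$ is the sum of a matrix of rank at most $k$, coming from $x$, and a matrix $Y_\eta$, coming from $\eta$. By Lemma~\ref{lem:sweep}(3) and the scaling of the columns, $\E\|Y_\eta\|_\HS^2=\sigma^2$. The squares of the singular values of $Y$ beyond the $k$-th sum to at most $\|Y_\eta\|_\HS^2$. Hence $\|Y'\|_\op^2\le\|Y_\eta\|_\HS^2/(K+1-k)$.

Let $\mathcal A$ be the event $\|\wh\Sigma-I\|_\HS\le\theta$. On $\mathcal A$, we have $\|T\|_\HS^2\le\operatorname{tr}\wh\Sigma\le2k$. Both $\mathcal A$ and $Y'T$ are determined before the thinning at level $i$. So Lemma~\ref{lem:sweep}(2) gives
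\begin{equation}\label{eq:m4}
\E\big[\one_{\mathcal A}\|D_iY'T\|_\HS^2\big]\le\frac{4k\sigma^2}{K+1-k}\le\gamma\sigma^2.
\end{equation}

\paragraph{Conclusion.}
Apply Markov's inequality to \eqref{eq:m1}--\eqref{eq:m4}. Except with probability $4\gamma/\theta^2=4/(1000n)$, the event $\mathcal A$ holds and each of the three terms of $\Xi$ has norm at most $\theta\sigma$. On $\mathcal A$, we have $\|\wh\Sigma^{-1}\|_\op\le2$ and $\|I-\wh\Sigma^{-1}\|_\op\le2\theta$. By \eqref{eq:identity},
\[
\|D_iX+Q_iN\|_\HS=\|\Xi\wh\Sigma^{-1}+Q_iN(I-\wh\Sigma^{-1})\|_\HS\le6\theta\sigma+2\theta\sigma.
\]
Together with \eqref{eq:goal}, this proves the lemma.\qed

\section{Energy Bounds for Fourier-sparse Signals}\label{sec:energy}
We need two inequalities. The first controls discretization. When a box is tiled by cubical cells, we write $g^\square$ for the function that replaces $g$ by its mean on each cell.

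\begin{lemma}\label{lem:cells}
Let $B=J_1\times\dots\times J_{d'}$ be tiled by cells of side $\Delta$. If $g$ is $k$-Fourier-sparse with frequencies in $[-F,F]^{d'}$, then
\[
\|g-g^\square\|_B\le\Delta\sum_{j}\big(2\pi F+9k^2/|J_j|\big)\|g\|_B.
\]
\end{lemma}

The second limits how much energy can lie on a rare set. It is needed only for Theorem~\ref{thm:whole}.

\begin{lemma}\label{lem:fourth}
Let $B$ be a box of dimension $d'\le d$, and let $\kappa:=k^3\Gamma(k,d)$. There is an explicit product density $\nu$ on $B$ such that, for every $k$-Fourier-sparse $g$, the mean of $|g|^4/\nu$ over $B$ is at most $\kappa\|g\|_B^4$. Consequently, by Cauchy--Schwarz, every measurable $S\subseteq B$ satisfies
\begin{equation}\label{eq:rare}
\|g\one_S\|_B^2\le\sqrt{\kappa\Pr\nolimits_\nu[S]}\;\|g\|_B^2.
\end{equation}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:cells}}
Let $V$ be the span of at most $k$ univariate waves with frequencies in $[-F,F]$, equipped with the norm $\|\cdot\|_J$. Differentiation is an operator $\partial$ on $V$ whose eigenvalues are imaginary and have modulus at most $2\pi F$. If $J=[s_0,s_1]$, then
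\[
\langle(\partial+\partial^*)g,g\rangle=\big(|g(s_1)|^2-|g(s_0)|^2\big)/|J|.
\]
So $\partial+\partial^*$ has rank at most two. By Lemma~\ref{lem:known}(1), its operator norm is at most $9k^2/|J|$.

In a Schur basis, $\partial$ is the sum of an imaginary diagonal matrix and a strictly upper triangular matrix $N$. Then $\partial+\partial^*=N+N^*$, so $\|N\|_\HS=\|\partial+\partial^*\|_\HS/\sqrt2\le9k^2/|J|$. Hence
\[
\|g'\|_J\le(2\pi F+9k^2/|J|)\|g\|_J\qquad\text{for all }g\in V.
\]
Apply this on every line parallel to an axis of $B$. The lemma then follows from Poincar\'e's inequality on the cells, which gives $\|g-g^\square\|_B\le\Delta\sum_j\|\partial_jg\|_B$.\qed

\subsection{Proof of Lemma~\ref{lem:fourth}}
After an affine change of variable, $B=[-1,1]^{d'}$ and $\|g\|_B=1$.

\paragraph{The case $k\le d$.}
Take $\nu=1$. The set $E:=\{t\in B:|g(t)|\ge e^k\}$ has relative volume at most $e^{-2k}$. Let $\lambda\ge2$ be an integer, and suppose that $|g(t)|>(eC_1\lambda)^k$. By Lemma~\ref{lem:known}(3), every segment $J\subseteq B$ through $t$ has $|J\setminus E|\le|J|/\lambda$. Thus $t\in E_\lambda$. By Lemma~\ref{lem:nsv}, such points have relative volume at most $e^{-2k\lambda}$. So the mean of $|g|^4$ is at most
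\[
(2eC_1)^{4k}+(eC_1)^{4k}\sum_{\lambda\ge2}\big((\lambda+1)^4e^{-2\lambda}\big)^k\le C^k.
\]
This is at most $\kappa$ when $C_0$ is large.

\paragraph{The case $k>d$.}
We first claim that every interior point $t$ satisfies
\begin{equation}\label{eq:interior}
|g(t)|^2\le2^{d'}k\prod_j(1-|t_j|)^{-1}.
\end{equation}
Let $V$ be the span of the waves of $g$. Let $B_0$ be the box centered at $0$ with side lengths $1-|t_j|$. For an orthonormal basis of $V$ on $t+B_0$, the sum of the squared moduli has mean at most $k$. So there is $u\in B_0$ with $|f(t+u)|^2\le k\|f\|_{t+B_0}^2$ for all $f\in V$. Taking $f=g(\cdot-u)$ gives $|g(t)|^2\le k\|g\|_{t+B_0-u}^2$. The box $t+B_0-u$ lies in $B$ and has volume $\prod_j(1-|t_j|)$. This proves \eqref{eq:interior}.

Now let $t\in B$ be arbitrary, and put $\lambda:=(d/k)^2<1$. Apply Lemma~\ref{lem:known}(2) to $s\mapsto g(st/(1+\lambda))$ at $s=1+\lambda$. This gives
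\[
|g(t)|\le C_1ke^{C_1d}\max_{|s|\le1}\big|g\big(st/(1+\lambda)\big)\big|.
\]
For $|s|\le1$, we have $1-|st_j|/(1+\lambda)\ge(1-|t_j|+\lambda)/2$. So \eqref{eq:interior} yields
\[
|g(t)|^2\le C^dk^3\prod_j(1-|t_j|+\lambda)^{-1}.
\]
Each factor of the product has mean $\ln(1+1/\lambda)\in[\ln2,\,2\ln(2+k/d)]$. Let $\nu$ be the product, normalized to have mean one. Then $|g|^2\le\kappa\nu$ when $C_0$ is large. Hence $|g|^4/\nu\le\kappa|g|^2$, and the lemma follows.\qed

\section{Lower Bounds}\label{sec:lower}
We prove Theorem~\ref{thm:lower} with two families of signals. In both, the noise erases the signal outside a small random set.

\begin{lemma}\label{lem:hide}
Let $(x,y)$ be a random instance such that $\Pr[y(t)\ne0]\le\rho$ for every fixed $t$. Suppose that an algorithm takes $m$ samples and achieves error less than $\|x\|$, with probability $2/3$, on each instance $\pm(x,y)$. Then $m\ge1/(3\rho)$.
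\end{lemma}
\begin{proof}
Choose the sign at random and fix the coins of the algorithm. When all answers are zero, it samples $m$ fixed points and returns a fixed $\tilde x$. With probability at least $1-m\rho$, the function $y$ vanishes at these points, and this event does not depend on the sign. By the triangle inequality, $\|\tilde x-x\|$ and $\|\tilde x+x\|$ cannot both be less than $\|x\|$. So the success probability is at most $(1+m\rho)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{A hidden diagonal.} Choose $s\in\{\pm1\}^\ell$ uniformly, and set
\[
z(t):=\frac1\ell\sum_{j\le\ell}s_j(2t_j-1),\qquad x:=(\sin z)^\ell,\qquad y:=x\cdot\one_{\{|z|>0.1\}}.
\]
The signal $x$ is $(\ell+1)$-Fourier-sparse, with frequencies in $[-1,1]^d$. The set on which $s_j(2t_j-1)\ge1/2$ for all $j\le\ell$ has volume $4^{-\ell}$, and there $z\in[1/2,1]$. So $\|x\|\ge(\frac12\sin\frac12)^\ell\ge0.2^\ell$. Also $\|y-x\|\le0.1^\ell\le2^{-\ell}\|x\|$. For fixed $t$, Hoeffding's inequality gives $\Pr[|z(t)|>0.1]\le2e^{-\ell/200}$. Lemma~\ref{lem:hide} proves the first bound.

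\medskip
\emph{Hidden scales.} Suppose that $\Lambda:=k/(10d)>1$, so that $\ell=d$. Choose $\ln\lambda_1,\dots,\ln\lambda_d$ independently and uniformly in $[0,\ln\Lambda]$. Let $g(t):=e^{-\langle\lambda,t\rangle}$. Then
\[
\|g\|^2=\prod_j\frac{1-e^{-2\lambda_j}}{2\lambda_j}\ge(3\Lambda)^{-d}\ge e^{-k/5}.
\]
On the window, $z:=\langle\lambda,t\rangle$ lies in $[0,k/10]$. There the Taylor polynomial of $e^{-z}$ of degree $k-1$ has error at most $(k/10)^k/k!\le e^{-k}$. In this polynomial, replace $z$ by $(e^{\bi\tau z}-1)/(\bi\tau)$. For small enough $\tau>0$, the result is a $k$-Fourier-sparse signal $x$ with frequencies in $[-1,1]^d$ and $|x-g|\le2e^{-k}$ on the window. Therefore
\[
\|x-g\|\le2e^{-0.9k}\|g\|\le8^{-d}\|g\|.
\]

Let $\psi(v):=\max\{v,1/v\}^{1/2}$, with $\psi(0):=\infty$. Define
\[
S:=\Big\{t:\prod_j\psi(\lambda_jt_j)\le256^d\Big\},\qquad y:=g\one_S.
\]
When $t$ has density proportional to $g^2$, the variables $\lambda_jt_j$ are independent, and each has density at most $2e^{-2v}/(1-e^{-2})$. Hence
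\[
\E_t\,\psi(\lambda_jt_j)\le\frac2{1-e^{-2}}\int_0^\infty(v^{-1/2}+v^{1/2})e^{-2v}\,dv<4.
\]
By Markov's inequality, $\|y-g\|^2\le64^{-d}\|g\|^2$. So $\|y-x\|\le2\cdot8^{-d}\|g\|\le2^{-d}\|x\|$.

On the other hand, fix $t$ and let $\lambda$ be random. Then
\[
\E_\lambda\frac1{\psi(\lambda_jt_j)}\le\frac1{\ln\Lambda}\int_{-\infty}^\infty e^{-|v|/2}\,dv=\frac4{\ln\Lambda}.
\]
By independence and Markov's inequality, $\Pr[t\in S]\le(1024/\ln\Lambda)^d$. Lemma~\ref{lem:hide} proves the second bound.

\medskip
If $k/d$ exceeds a large constant, the second bound is at least $\Gamma(k,d)^{1/2}/3$. Otherwise $\Gamma(k,d)\le C^\ell$, and the first bound is at least $\Gamma(k,d)^c/6$.
\end{proof}

\section{Main Results}\label{sec:main}
Theorems~\ref{thm:main} and~\ref{thm:whole} use the same reduction, so we prove them together.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:whole}]
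Let $q:=36k^2$, and let $b$ be the least integer with
\[
\Delta:=q^{-b}\le\frac{\delta}{4d(2\pi F+9k^2)}.
\]
Tile $[0,1]^d$ by cells of side $\Delta$. Name a cell by the $b$ base-$q$ digits of its first coordinate, most significant first, then by those of its second coordinate, and so on. This identifies the cells with $[q]^n$, where $n:=db=O(d\log(2kdF/\delta))$. By Lemma~\ref{lem:cells},
\begin{equation}\label{eq:disc}
\|x-x^\square\|\le\delta\|x\|/4.
\end{equation}

\emph{The row spaces.} Consider a cut $i=(j-1)b+r<n$ with $0\le r<b$. A prefix fixes the cells of the first $j-1$ coordinates and a translation of the $j$-th. A suffix names a cell of the box
\[
B_i:=[0,q^{-r}]\times[0,1]^{d-j}.
\]
Each wave factors over the coordinates, and a translation multiplies it by a scalar. So every element of the row space $V_i$ of $x^\square$ has the form $g^\square$, where $g$ is a combination of $k$ fixed waves on $B_i$ with frequencies bounded by $F$. In particular, $\dim V_i\le k$. At the last cut, $\dim V_n\le1$.

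\emph{The noisy tensor.} Let $\epsilon_1:=\epsilon/3$. For each cell, let $y^\circ$ be the average of $y$ at $s:=\lceil200/\epsilon_1^2\rceil$ independent uniform points of that cell. We generate and store an entry of $y^\circ$ when it is first read. Then
\[
\E\|y^\circ-y^\square\|^2=\|y-y^\square\|^2/s\le\|y-x^\square\|^2/s,\qquad\|y^\square-x^\square\|\le\|y-x^\square\|.
\]
By Markov's inequality and \eqref{eq:disc}, with probability $0.995$,
\begin{equation}\label{eq:noise}
\|y^\circ-x^\square\|\le(1+\epsilon_1)\big(\|\eta\|+\delta\|x\|/4\big).
\end{equation}
We run Algorithm~\ref{alg:sweep} on $y^\circ$ with accuracy $\epsilon_1$, and return its output as a function $\tilde x$ that is constant on cells. Its width is $O(kn^3/\epsilon^2)$. If Theorem~\ref{thm:tensor} succeeds on a set $G$, then \eqref{eq:disc} and \eqref{eq:noise} give
\[
\|(\tilde x-x)\one_G\|\le(1+\epsilon_1)^2\big(\|\eta\|+\delta\|x\|/4\big)+\delta\|x\|/4\le(1+\epsilon)\|\eta\|+\delta\|x\|.
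\]
The total failure probability is at most $0.01$. It remains to choose the densities $\nu_i$ and the trimming parameter.

\emph{Theorem~\ref{thm:main}.} Take $\nu_i=1$, and use $\beta/n$ in place of $\beta$. By a union bound, the set $G$ in Theorem~\ref{thm:tensor}(a) has volume at least $1-\beta$. It does not depend on the noise.

\emph{Theorem~\ref{thm:whole}.} For $i<n$, let $\nu_i$ be the cell average of the density that Lemma~\ref{lem:fourth} gives on $B_i$. It is a product of univariate densities with elementary distribution functions, so we can sample and evaluate it efficiently. Take $\theta:=\epsilon_1/(16n)$ and $\beta:=\theta^4/(16\kappa)$.

We verify the hypothesis of Theorem~\ref{thm:tensor}(b). Let $g^\square\in V_i$. The first side of $B_i$ has length at least $q\Delta$, so Lemma~\ref{lem:cells} gives
\[
\|g-g^\square\|\le\Big(\frac\delta4+\frac{9k^2}q\Big)\|g\|\le\frac12\|g\|.
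\]
Thus $\|g\|\le2\|g^\square\|$. Since $S_i$ is a union of cells, Jensen's inequality and \eqref{eq:rare} give
\[
\|g^\square\one_{S_i}\|^2\le\|g\one_{S_i}\|^2\le4\sqrt{\kappa\beta}\,\|g^\square\|^2=\theta^2\|g^\square\|^2.
\]
At the last cut there is a single suffix, so $S_n$ is empty. Hence we may take $G=[0,1]^d$. The cost is linear in $1/\beta$, and so it is linear in $\Gamma(k,d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lp}]
Run the algorithm of Theorem~\ref{thm:main} with $\epsilon/2$ in place of both $\epsilon$ and $\delta$.

For the first part, $\E\|\tilde x\|^2\le\E\|y^\circ\|^2\le\|y\|^2$ by Theorem~\ref{thm:tensor} and Jensen's inequality. So $\|\tilde x-x\|\le11(\|x\|+\|\eta\|)$ with probability $0.99$. By H\"older's inequality,
\[
\|\tilde x-x\|_{L^p}\le\|(\tilde x-x)\one_G\|+\beta^{1/p-1/2}\|\tilde x-x\|.
\]
It suffices to choose $\beta$ with $\beta^{1/p-1/2}=\epsilon/22$.

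For the second part, project each value of $\tilde x$ onto the disc of radius $A$. This does not increase the error at any point, and the error outside $G$ becomes at most $2A\sqrt\beta$. Since $\|x\|\le A$, it suffices to choose $\beta=\epsilon^2/16$.
\end{proof}

\begin{thebibliography}{BBBKV00}
\small
\bibitem[BBBKV00]{BBBKV00} A. Beimel, F. Bergadano, N. Bshouty, E. Kushilevitz, and S. Varricchio. Learning functions represented as multiplicity automata. \emph{J. ACM}, 47, 2000.
\bibitem[BBK+25]{BBK25} A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, and E. Tang. Learning the closest product state. In \emph{STOC}, 2025. arXiv:2411.04283.
\bibitem[BE00]{BE00} P. Borwein and T. Erd\'elyi. Pointwise Remez- and Nikolskii-type inequalities for exponential sums. \emph{Math. Ann.}, 316, 2000.
\bibitem[CCSW26a]{CCSW26a} D. Cai, X. Chen, X. Shao, and Y. Wang. Improved algorithms for learning Fourier-sparse signals. arXiv:2608.06385, 2026.
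\bibitem[CCSW26b]{CCSW26b} D. Cai, X. Chen, X. Shao, and Y. Wang. Learning Fourier-sparse signals and multiband signals. arXiv:2609.02977, 2026.
\bibitem[CKPS16]{CKPS16} X. Chen, D. Kane, E. Price, and Z. Song. Fourier-sparse interpolation without a frequency gap. In \emph{FOCS}, 2016.
\bibitem[CL26]{CL26} M. Cheraghchi and J. Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334, 2026.
\bibitem[CP19]{CP19} X. Chen and E. Price. Active regression via linear-sample sparsification. In \emph{COLT}, 2019.
\bibitem[DK25]{DK25} I. Diakonikolas and D. Kane. Implicit high-order moment tensor estimation and learning latent variable models. In \emph{FOCS}, 2025. arXiv:2411.15669.
\bibitem[DT04]{DT04} J.-C. Deville and Y. Till\'e. Efficient balanced sampling: the cube method. \emph{Biometrika}, 91, 2004.
\bibitem[DV04]{DV04} J. Dunagan and S. Vempala. Optimal outlier removal in high-dimensional spaces. \emph{J. Comput. Syst. Sci.}, 68, 2004.
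\bibitem[Erd17]{Erd17} T. Erd\'elyi. Inequalities for exponential sums. \emph{Sb. Math.}, 208, 2017.
\bibitem[GLS25]{GLS25} N. Golowich, A. Liu, and A. Shetty. Provably learning from modern language models via low logit rank. Preprint, 2025.
\bibitem[HK15]{HK15} Q. Huang and S. Kakade. Super-resolution off the grid. In \emph{NeurIPS}, 2015.
\bibitem[JLS23]{JLS23} Y. Jin, D. Liu, and Z. Song. Super-resolution and robust sparse continuous Fourier transform in any constant dimension: nearly linear time and sample complexity. In \emph{SODA}, 2023.
\bibitem[Kho11]{Kho11} B. Khoromskij. $O(d\log N)$-quantics approximation of $N$-$d$ tensors in high-dimensional numerical modeling. \emph{Constr. Approx.}, 34, 2011.
\bibitem[KKLZ26]{KKLZ26} A. Kalavasis, P. Kothari, S. Li, and M. Zampetakis. Learning mixture models via efficient high-dimensional sparse Fourier transforms. arXiv:2601.05157, 2026.
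\bibitem[KVZ19]{KVZ19} M. Kapralov, A. Velingker, and A. Zandieh. Dimension-independent sparse Fourier transform. In \emph{SODA}, 2019.
\bibitem[LL12]{LL12} C. Litterer and T. Lyons. High order recombination and an application to cubature on Wiener space. \emph{Ann. Appl. Probab.}, 22, 2012.
\bibitem[LLM22]{LLM22} J. Li, A. Liu, and A. Moitra. Robust model selection and nearly-proper learning for GMMs. In \emph{NeurIPS}, 2022.
\bibitem[LM25]{LM25} A. Liu and A. Moitra. Model stealing for any low-rank language model. In \emph{STOC}, 2025.
\bibitem[Mar76]{Mar76} R. Maronna. Robust $M$-estimators of multivariate location and scatter. \emph{Ann. Statist.}, 4, 1976.
\bibitem[Moi15]{Moi15} A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. In \emph{STOC}, 2015.
\bibitem[MWZ24]{MWZ24} A. Mahankali, D. Woodruff, and Z. Zhang. Near-linear time and fixed-parameter tractable algorithms for tensor decompositions. In \emph{ITCS}, 2024.
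\bibitem[Naz94]{Naz94} F. Nazarov. Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type. \emph{St. Petersburg Math. J.}, 5, 1994.
\bibitem[NSV03]{NSV03} F. Nazarov, M. Sodin, and A. Volberg. The geometric Kannan--Lov\'asz--Simonovits lemma, dimension-free estimates for the distribution of the values of polynomials, and the distribution of the zeros of random analytic functions. \emph{St. Petersburg Math. J.}, 14, 2003.
\bibitem[Ose11]{Ose11} I. Oseledets. Tensor-train decomposition. \emph{SIAM J. Sci. Comput.}, 33, 2011.
\bibitem[OT10]{OT10} I. Oseledets and E. Tyrtyshnikov. TT-cross approximation for multidimensional arrays. \emph{Linear Algebra Appl.}, 432, 2010.
\bibitem[Sav14]{Sav14} D. Savostyanov. Quasioptimality of maximum-volume cross interpolation of tensors. \emph{Linear Algebra Appl.}, 458, 2014.
\bibitem[SSWZ23]{SSWZ23} Z. Song, B. Sun, O. Weinstein, and R. Zhang. Quartic samples suffice for Fourier interpolation. In \emph{FOCS}, 2023.
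\bibitem[Zha26]{Zha26} R. Zhang. Optimal extrapolation bounds for sparse Fourier sums. arXiv:2607.10501, 2026.
\end{thebibliography}

\end{document}
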